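# Widths of cycles in nonnegatively curved manifolds

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the mod 2 Almgren widths of a closed manifold of nonnegative sectional curvature in every codimension, up to a factor depending only on the dimension. They agree with the widths of a rectangular box whose sides are the Urysohn widths of the manifold. They can also be computed from the volumes of metric balls.

## 1 Introduction

The Urysohn width $w_k(M)$ is the infimum of the numbers $w$ such that $M$ maps continuously to a $k$-dimensional polyhedron with fibers of diameter at most $w$. For a rectangular box, $w_0\ge\dots\ge w_{n-1}$ are comparable to the side lengths. Gromov [Gro88] conjectured that a nonnegatively curved manifold has roughly the volume of the box with these sides, and Perelman proved this. We write $a\asymp b$ if $a/b$ lies between two positive constants depending only on $n$.

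**Theorem 1.1.** [Per95] *If $M^n$ is closed and connected with $\sec\ge0$, then $\operatorname{vol}M\asymp w_0(M)\cdots w_{n-1}(M)$.*

The Almgren width $W_j(M)$ is the infimum of the numbers $L$ such that $M$ can be swept out by mod 2 cycles of dimension $j$ and mass at most $L$. It is the basic min-max value of the $j$-dimensional area. For a box it is comparable to the product of the $j$ shortest sides [Gut07].

**Question 1.2.** *Does a nonnegatively curved manifold have the same Almgren widths as its box?*

A positive answer contains the width–volume inequality $W_j\le C(n)\operatorname{vol}^{j/n}$. That inequality holds for Euclidean domains, but not for general Riemannian manifolds [Gut07]. It is known for $j=n-1$ when $\operatorname{Ric}\ge0$ [GL17, Sab17], and for $j=1$, $n=3$ when $\operatorname{Ric}>0$ [LZ18]. In the other direction, min-max theory and the Heintze–Karcher inequality give $W_j\ge c(n)\operatorname{vol}/\operatorname{diam}^{n-j}$ when $\sec\ge 0$ (cf. [Gro10]). Both bounds can be off by arbitrarily large factors when $M$ is collapsed.

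We answer Question 1.2 in all dimensions and codimensions. Put
$$Q_m(M)=\sup_{x\in M,\ r>0}\frac{\operatorname{vol}B(x,r)}{r^m}.$$

**Theorem 1.3.** *Let $M^n$ be closed and connected with $\sec\ge0$, and let $1\le j\le n-1$. Then*
$$W_j(M)\asymp Q_{n-j}(M)\asymp w_{n-j}(M)\cdots w_{n-1}(M).$$
*The upper bound is achieved by a sweepout parametrized by $S^{n-j}$. The lower bound holds for all parameter spaces.*

Set $W_n=\operatorname{vol}$. Since the $w_k$ decrease, we obtain the following.

**Corollary 1.4.** *Under the same assumptions, $W_i^{1/i}\le C(n)\,W_j^{1/j}$ for $1\le i\le j\le n$.*

**Example 1.5.** The round lens space $L(p^2+1;1,p)$ has injectivity radius comparable to $1/p$ along its Clifford torus. Hence $W_1\ge c/p$. It also contains a closed geodesic of length $2\pi/(p^2+1)$. So the lower bound in Theorem 1.3 cannot come from a lower bound on the mass of all minimal varieties.

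Here is an outline of the proof. Put $m=n-j$.

Around each point we take the largest scale at which $M$ looks more than $m$-dimensional. Below this scale, $j$-cycles can be contracted without increasing their mass. To prove this we use Perelman's averages of distance functions [Per93]. Kapovitch [Kap05] showed that these are partially concave under collapse and give handle decompositions with small indices. Section 3 proves the uniform version that we need.

Above this scale, $M$ maps to an $m$-dimensional polyhedron with small fibers, by [LLNR22]. Projecting the polyhedron to $\mathbb R^m$ gives a sweepout whose members are sums of an uncontrolled number of fibers. In Section 4 we prove a version of Gromov's Betti number theorem [Gro81] with control of mass. It lets us move all these fibers into one $\mathbb Z_2$-vector space of bounded dimension, where their sums have bounded mass. This step is related to Guth's cancellation method [Gut07] and to Steenrod's stability theorem for symmetric products. The sweepout is assembled in Section 5.

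The lower bound, in Section 6, combines a local Heintze–Karcher inequality with Gromov's method of successive fillings [Gro83]. Section 7 compares $Q_m$ with the Urysohn widths.

## 2 Notations and conventions

Throughout, $M$ and $j$ are as in Theorem 1.3 and $m=n-j$. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $n$. We write $|xy|$ for distance, $d_x$ for the distance function from $x$, and $\tilde\angle$ for Euclidean comparison angles.

All coefficients are in $\mathbb Z_2$. Chains in $M$ are flat chains of finite mass whose boundaries have finite mass. They are rectifiable and satisfy the compactness theorem [Fle66]. The mass of $T$ is $|T|$, and the mass of a family is the supremum of the masses of its members.

Let $F$ be a flat continuous family of $j$-cycles parametrized by a finite complex $X$. For each $\varepsilon>0$, a sufficiently fine subdivision of $X$ admits a chain map $\Gamma$ from simplicial $i$-chains to $(j+i)$-chains of $M$ such that $\Gamma(v)=F(v)$ on vertices and $|\Gamma(\sigma)|<\varepsilon$ on all other simplices. For small $\varepsilon$, the induced map $H_m(X)\to H_n(M)$ does not depend on the choices [Alm62, Gut09]. We call $F$ a *sweepout* if this map is nonzero. The width $W_j(M)$ is the infimum of the masses of sweepouts.

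A family of cycles over a simplex $\Delta$ is *tame* if it is a finite sum
$$F(y)=\sum_a\Phi_a(y,\cdot)_\#T_a,$$
where the $T_a$ are cycles and the maps $\Phi_a\colon\Delta\times\operatorname{spt}T_a\to M$ are Lipschitz. It is *carried* by a set if the $\Phi_a$ can be chosen with values in that set. Its swept chain is
$$\operatorname{sw}F=\sum_a(\Phi_a)_\#(\Delta\times T_a).$$

This chain depends only on $F$. Indeed, consider the sum of the corresponding graph chains in $\Delta\times M$. Its tangent planes project onto those of $\Delta$ almost everywhere, and its slices are the $F(y)$. If $F=0$, it vanishes by the coarea formula.

The operation $\operatorname{sw}$ commutes with boundaries and with subdivision. For a family that is tame on each simplex, we may therefore take $\Gamma=\operatorname{sw}$. If $F_1$ is a tame path from $T$ to $T'$ and $F_2$ is one from $T'$ to $T''$, then $F_1+F_2+T'$ is a tame path from $T$ to $T''$.

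**Lemma 2.1.** *Let finitely many ordered balls $B_\alpha=B(x_\alpha,r_\alpha)$ cover the support of an $i$-cycle $T$. Suppose that each $2B_\alpha$ meets at most $D$ other doubled balls, and that the radii of two such balls differ by a factor of at most 2. Then each $p$-simplex $\sigma$ of the nerve of $\{2B_\alpha\}$ can be assigned an $(i-p)$-chain $T_\sigma$ in $\bigcap_{\alpha\in\sigma}2B_\alpha$ so that*
$$\sum_\alpha T_\alpha=T,\qquad \partial T_\sigma=\sum_{\beta\notin\sigma}T_{\sigma\cup\beta},\tag{2.1}$$
*and $|T_\sigma|\le C(D)\,r_\alpha^{-p}\,|T\llcorner2B_\alpha|$ for $\alpha=\min\sigma$.*

*Proof.* Choose generic radii $t_\alpha\in(r_\alpha,2r_\alpha)$ in order. At step $\alpha$, at most $C(D)$ iterated slices of $T$ by earlier spheres meet $2B_\alpha$; we count $T$ itself among them. By the coarea inequality, we can choose $t_\alpha$ so that each such slice $S$ satisfies
$$|\langle S,d_{x_\alpha},t_\alpha\rangle|\le C(D)\,|S\llcorner2B_\alpha|/r_\alpha .$$

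Put $U_\alpha=B(x_\alpha,t_\alpha)$. For $\sigma=\{\alpha_0<\dots<\alpha_p\}$, slice $T$ by the spheres with indices $\alpha_0,\dots,\alpha_{p-1}$. Let $T_\sigma$ be the restriction of the result to
$$U_{\alpha_p}\setminus\bigcup_{\beta<\alpha_p,\ \beta\notin\sigma}U_\beta .$$
The part of $\partial T_\sigma$ on a sphere with index $\beta<\alpha_p$, $\beta\notin\sigma$, is $T_{\sigma\cup\beta}$. Divide the part on the sphere $\alpha_p$ according to the first $U_\beta$ containing the point. This gives the terms with $\beta>\alpha_p$. □

Fix $\ell=\ell(n)$ such that $\mathbb R^n$ does not contain $\ell$ unit vectors with pairwise angles at least $1/2$. Define
$$h_{x,R}(y)=\operatorname{dist}\big(y,M\setminus B(x,R)\big)-R,$$
with value $+\infty$ if $B(x,R)=M$. When finite, this function is 1-Lipschitz and vanishes at $x$. On $B(x,R/2)$ it satisfies $\operatorname{Hess}h_{x,R}\le(2/R)g$ in the sense of distributions.

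**Lemma 2.2.** *If $0<|xy|\le R/10$, $h_{x,R}(y)>-|xy|/2$ and $|xq|\ge R$, then $\tilde\angle yxq\ge1$.*

*Proof.* A shortest path from $y$ to $q$ meets the sphere of radius $R$ about $x$. Hence $|yq|>|xq|-|xy|/2$. The law of cosines gives $\cos\tilde\angle yxq<\frac12+\frac3{80}<\cos1$. □

## 3 Contracting cycles in thick balls

Choose $A=A(n)\ge5^n$ with the following property. For every $0<\delta<1$ and every $j$-plane $P\subset\mathbb R^n$, a set of unit vectors with pairwise angles at least $\delta/2$ has at most $A\delta^{1-m}/8$ elements whose projections to $P$ have length at most $\delta$. This is possible because such vectors lie within $2\delta$ of the unit sphere $S^{m-1}\subset P^\perp$.

**Definition 3.1.** A ball $\bar B(x,r)$ is *$\delta$-thick* if it contains more than $A\delta^{-m}$ points with pairwise distances at least $\delta r$.

Move these points proportionally towards $x$ along shortest paths. Toponogov's theorem shows that all smaller concentric balls are $\delta$-thick as well.

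**Proposition 3.2.** *There is $c_\delta=c(n,\delta)>0$ such that every $\delta$-thick ball $\bar B(x,r)$ admits a Lipschitz homotopy $H_t\colon\bar B(x,c_\delta r)\to B(x,r)$, $0\le t\le1$, with the following properties:*

1. *$H_0$ is the inclusion;*
2. *$|(H_t)_\#T|\le|T|$ for every $j$-chain $T$ in $\bar B(x,c_\delta r)$;*
3. *$H_1$ factors by Lipschitz maps through a polyhedron of dimension at most $j-1$.*

*In particular, every cycle of dimension at least $j$ in $\bar B(x,c_\delta r)$ bounds in $B(x,r)$.*

*Proof.* Assume $r=1$. Discard at most one of the given points, and sort the others into shells of width $\delta/2$ about $x$. This gives $N\ge A\delta^{1-m}/4$ points $q_\beta$ whose distances from $x$ lie in $[\delta/2,1]$ and differ by at most $\delta/2$.

For $z\in B(x,\delta/10)$, the law of cosines gives $\tilde\angle q_\beta zq_\gamma\ge\delta/2$ when $\beta\ne\gamma$. By the choice of $A$, for almost every such $z$ and every $j$-plane $P\subset T_zM$,
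$$\frac1N\sum_\beta|\operatorname{pr}_P\nabla d_{q_\beta}|^2\ge\frac{\delta^2}2.\tag{3.1}$$

Put $\theta=\delta^2/(100n)$ and $\rho_l=\theta^l\delta/10$. We claim that for some $1\le l\le\ell$, we have $h_{x,\rho_{l-1}}\le-\rho_l/2$ on the sphere of radius $\rho_l$ about $x$. Otherwise, choose a violating point for each $l$. Lemma 2.2 then gives $\ell$ directions at $x$ with pairwise angles at least 1, which is impossible.

Fix such an $l$ and write $R=\rho_{l-1}$, $\rho=\rho_l$. On $B(x,2\rho)$ define
$$f=5h_{x,R}+\frac1N\sum_\beta\phi\big(d_{q_\beta}-|xq_\beta|\big),\qquad \phi(t)=t-\frac{t^2}{4\rho}.$$
Here $0\le\phi'\le2$ and $\phi''=-1/(2\rho)$. Thus $f$ is 7-Lipschitz, $f(x)=0$, and $f\le-3\rho/2$ on the sphere of radius $\rho$.

Since $\operatorname{Hess}d_{q_\beta}\le g/R$, we have the distributional inequality
$$\operatorname{Hess}f\le\frac{12}Rg-\frac1{2\rho N}\sum_\beta\nabla d_{q_\beta}\otimes\nabla d_{q_\beta}.$$
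By (3.1), the right side has trace at most $-\delta^2/(8\rho)$ on every $j$-plane, almost everywhere.

Smooth $f$ by Riemannian convolution, as in [Wu87]. In a local orthonormal frame, the result is an average of functions $f\circ\psi$, where the $\psi$ are local diffeomorphisms arbitrarily $C^2$-close to the identity. Our trace inequality survives such compositions with an arbitrarily small error, and it is preserved by averaging. After a further perturbation, we obtain a Morse function $\hat f$ near $\bar B(x,\rho)$ with $|\hat f-f|<\rho/10$ and
$$\operatorname{tr}_P\operatorname{Hess}\hat f\le-b<0\quad\text{for all $j$-planes }P.$$

Let $a$ be a regular value close to $-\rho$. The domain $\Omega=\{\hat f\ge a\}\cap B(x,\rho)$ is compact and contains $\bar B(x,\rho/10)$ in its interior. The gradient flow of $\hat f$ maps $\Omega$ into itself. In time $t$ it multiplies $j$-dimensional volume by at most $e^{-bt}$.

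All critical points of $-\hat f$ have index at most $j-1$. So $\Omega$ is homotopy equivalent to a finite polyhedron of dimension at most $j-1$. Hence there is a Lipschitz homotopy from $\operatorname{id}_\Omega$ to a map factoring as in (3). Let $K$ be its Lipschitz constant, which may depend on $M$.

Run the gradient flow until $K^je^{-bt}\le1$, and then apply this homotopy. This gives $H$, with $c_\delta=\rho_\ell/10$. □

## 4 A Betti number theorem with control of mass

**Proposition 4.1.** *There are $\nu=\nu(n)$ and $C_0=C_0(n)$ such that any list of $\nu$ cycles of dimension $j$ and mass at most $\mu$ has a nonempty subsum that is joined to $0$ by a tame path of mass at most $C_0\mu$.*

We follow the induction of [Gro81], with isotopies replaced by gradient flows. Recall that if $\operatorname{Hess}h\le\lambda g$, then the time $t$ gradient flow of $h$ is $e^{\lambda t}$-Lipschitz, and $h$ increases along it at the rate $|\nabla h|^2$ [Pet07].

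*Proof.* Fix $\Lambda=\Lambda(n)\ge1000$ so large that moving $x$ by at most $2r$ changes $\tilde\angle yxy'$ by at most $1/(2\ell)$ whenever $|xy|,|xy'|\ge\Lambda r$.

For $0\le l\le\ell$, say that $\bar B(x,r)$ has *depth $l$* if there are $l$ points at distance at least $\Lambda r$ from $x$ whose pairwise comparison angles at $x$ are at least $1-l/(2\ell)$. Every ball has depth 0, and no ball has depth $\ell$. We prove the following by downward induction on $l$.

$(*_l)$ *There are $\nu_l,C_l$ depending only on $n$ with this property. Given $\nu_l$ cycles of the same dimension $i$ and mass at most $\mu$ in a ball $\bar B(x,r)$ of depth $l$, some nonempty subsum is joined to $0$ by a tame path of mass at most $C_l\mu$, and also bounds a chain of mass at most $C_l\mu r$ in $B(x,10r)$.*

The case $l=\ell$ is vacuous, and the case $l=0$ gives the proposition. Assume $(*_{l+1})$ and put $R=\Lambda r/2$.

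**Step 1.** For $t\le r$, call $\bar B(z,t)$ *compressible* if there is $z'\in\bar B(z,t)$ such that $h=h_{z',R}$ satisfies
$$h(y)\le-|z'y|/2\quad\text{whenever }t/4\le|z'y|\le5t.$$
On this annulus, the Hessian bound along a shortest path to $z'$ gives $|\nabla h|\ge1/3$.

A gradient curve starting in $\bar B(z,t)$ has $h\ge-2t$, so it stays in $B(z',5t)$. It lies in the annulus while $h<-t/4$. After time $18t$ it therefore has $h\ge-t/4$ and lies in $\bar B(z',t/2)$. If $h=+\infty$, compressibility means that $M\subset B(z',t/4)$, and no deformation is needed.

Starting from $\bar B(x,r)$, repeat this halving as long as possible. The total time is at most $36r$. Thus all the resulting maps are 2-Lipschitz, and their tracks have length at most $36r$ and lie in $B(x,7r)$. It is enough to prove the conclusion for the image cycles, still with fillings in $B(x,10r)$.

If the process never stops, we reach an almost Euclidean ball and contract it radially. For $i=0$ we first pass to a subsum with an even number of points.

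Otherwise the cycles lie in an incompressible ball $\bar B(z,t)\subset\bar B(x,2r)$. For each $z'\in\bar B(z,t)$, there is then a point $y$ violating the displayed inequality. Add it to the $l$ points given by the depth assumption. By Lemma 2.2,
$$\bar B(z',t')\text{ has depth }l+1\quad\text{for all }z'\in\bar B(z,t),\ t'\le t/(4\Lambda).\tag{4.1}$$

**Step 2.** Cover $\bar B(z,t)$ by at most $C$ balls of radius $t_0=30^{-n-2}t/(4\Lambda)$ with centers $x_\alpha\in\bar B(z,t)$. Lemma 2.1 assigns to each cycle $T$ of our list a system $(T_\sigma)$ satisfying (2.1), with $|T_\sigma|\le C\mu t^{-\dim\sigma}$. When we add cycles, we add their systems.

Suppose that, in every system, $T_\sigma=0$ for $\dim\sigma>p$, and $T_\sigma$ is supported in $\bar B(x_\alpha,t')$ for each $\alpha\in\sigma$. Initially this holds with $p=i$ and $t'=2t_0$. The chains $T_\sigma$ with $\dim\sigma=p$ are then cycles.

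Fix one such $\sigma$ and divide the list into blocks of length $\nu_{l+1}$. By (4.1), we can apply $(*_{l+1})$ to the cycles $T_\sigma$ of each block. Replace the block by the resulting subsum. Do this successively for all $p$-simplices. The conclusions already obtained survive, with larger constants. The length of the list is divided by a bounded factor.

If $p\ge1$, each remaining system now has fillings $\partial S_\sigma=T_\sigma$ with $|S_\sigma|\le C\mu t^{1-p}$. Replace these $T_\sigma$ by 0. For each $(p-1)$-simplex $\tau$, replace $T_\tau$ by
$$T_\tau+\sum_{\sigma\supset\tau}S_\sigma .$$
Equations (2.1) still hold, because each $S_\sigma$ occurs twice at the next level. So our assumption holds with $p-1$ and $12t'$ in place of $p$ and $t'$. The choice of $t_0$ keeps all radii in the range (4.1).

When $p=0$, we have $T=\sum_\alpha T_\alpha$, and each $T_\alpha$ has the required path and filling. If $\nu_l$ is large enough, the list is still nonempty. This proves $(*_l)$. □

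**Corollary 4.2.** *For every $\mu>0$ there is a finite vector space $\Pi$ of $j$-cycles, all of mass at most $\nu\mu$, with the following property. For each $j$-cycle $T$ with $|T|\le\mu$, there is $T'\in\Pi$ such that $T+T'$ is joined to $0$ by a tame path of mass at most $C_0\mu$.*

*Proof.* Choose a maximal list of $j$-cycles of mass at most $\mu$ in which no nonempty subsum has such a path. It has fewer than $\nu$ members. Let $\Pi$ be its span. After adjoining $T$, some subsum has such a path, and this subsum must involve $T$. □

## 5 Construction of sweepouts

The $k$-dimensional Hausdorff content of a set is the infimum of $\sum r_i^k$ over its covers by balls of radii $r_i$. We use the following theorem of Liokumovich, Lishak, Nabutovsky and Rotman.

**Theorem 5.1.** [LLNR22] *There is $\varepsilon_m>0$ such that a compact metric space has $w_m\le R$ if all its balls of radius $R$ have $(m+1)$-dimensional Hausdorff content less than $\varepsilon_mR^{m+1}$.*

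**Proposition 5.2.** *For a suitable $\delta=\delta(n)$, there is a sweepout of $M$ by $j$-cycles, parametrized by $S^m$, of mass at most $CQ^*$, where*
$$Q^*=\sup\{r^{-m}\operatorname{vol}B(x,r):\bar B(x,r)\text{ is $\delta$-thick}\}\le Q_m.$$

*Proof.* We choose a small $\delta=\delta(n)$ and then a much smaller $\eta=\eta(n)$. In Step 1 the constants are independent of both.

**Step 1: a cover whose nerve has bounded Urysohn width.** Let $r(x)$ be the supremum of the radii of $\delta$-thick balls centered at $x$. It is finite. Since $n>m$, almost Euclidean balls are $\delta$-thick when $\delta$ is small, and so $\inf r>0$. Put
$$s(x)=\inf_y\,\big(r(y)+|xy|\big).$$
This function is 1-Lipschitz, and $0<s(x)\le r(x)$.

Given $x$, choose $y$ with $r(y)+|xy|<2s(x)$. The ball $\bar B(y,3s(x))$ is not $\delta$-thick and contains $B(x,s(x))$. Therefore
$$B(x,s(x))\text{ is covered by at most }A\delta^{-m}\text{ balls of radius }3\delta s(x).\tag{5.1}$$

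Choose a maximal set $\{x_\alpha\}$ with $|x_\alpha x_\beta|\ge\eta\min(s_\alpha,s_\beta)$, where $s_\alpha=s(x_\alpha)$. The balls $B_\alpha=B(x_\alpha,\eta s_\alpha)$ cover $M$. By Bishop–Gromov, they satisfy the assumptions of Lemma 2.1 with $D=D(n)$.

Let $N$ be the nerve of $\{2B_\alpha\}$, with the length metric obtained from regular simplices with unit edges. On vertices, this metric is comparable to the graph metric.

Vertices within graph distance $1/(100\eta)$ of $\alpha$ have their centers in $B(x_\alpha,s_\alpha/2)$. Suppose two of these centers are within $6\delta s_\alpha$ of each other. Subdividing a shortest path between them into steps of length $\eta s_\alpha/10$ shows that their graph distance is at most $C\delta/\eta$.

By (5.1), every ball of radius $R=c/\eta$ in $N$ therefore has content at most
$$A\delta^{-m}(C\delta/\eta)^{m+1}\le C'\delta R^{m+1}.$$
Fix $\delta$ so that $C'\delta<\varepsilon_m$. Theorem 5.1 gives a map $u\colon N\to Y$ to a finite polyhedron of dimension at most $m$, with fibers of diameter at most $2R$.

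**Step 2: families attached to simplices.** Apply Lemma 2.1 to the fundamental cycle $[M]$. Extend $\sigma\mapsto M_\sigma$ linearly to cochains of $N$. Write $\partial^*$ for the coboundary and $\mathbf 1$ for the sum of all vertices. Then
$$\partial M_e=M_{\partial^*e},\qquad M_{\mathbf 1}=[M],\qquad |M_\sigma|\le CQ^*\ \text{ if }\dim\sigma=m.$$
Form the chain complex $E$ with $E_i=C^{m-i}(N)$ for $1\le i\le m$, and with $E_0$ the space of $m$-cocycles.

Let $G_i$ be the vector space of tame families of $j$-cycles over $\Delta^i$. These spaces form a simplicial vector space $G$. Its normalized complex $\mathcal G$ consists of the families that vanish on all faces except the zeroth. The differential is restriction to that face. The map $\operatorname{sw}$ is a chain map on $\mathcal G$.

We construct a chain map $\Theta\colon E\to\mathcal G$ with $\Theta(e)=M_e$ on $E_0$. For each simplex $\sigma$ of dimension $m-i<m$, we require that $\Theta(\sigma)$ have mass at most $CQ^*$ and be carried by $B(x_\alpha,a_i\eta s_\alpha)$ for every $\alpha\in\sigma$. Here $a_0=2$ and $a_{i+1}=10a_i/c_\delta$. Fix $\eta$ so that $a_{m+1}\eta<1$. Proposition 3.2 then applies to all the balls used below.

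Suppose $\Theta$ is defined in degrees less than $i$, and let $\dim\sigma=m-i$. The family $F=\Theta(\partial^*\sigma)$ is a cycle in $\mathcal G_{i-1}$. Its mass is at most $CQ^*$, since $\sigma$ has at most $D$ cofaces. Take $H$ from Proposition 3.2 on the ball of radius $a_{i-1}\eta s_\alpha$ about $x_\alpha$, where $\alpha=\min\sigma$.

Write points of $\Delta^i$ as $(1-t)y+tv_0$, with $y$ in the face opposite the vertex $v_0$. Set
$$\Theta(\sigma)\big((1-t)y+tv_0\big)=(H_{\min(2t,1)})_\#F(y).$$
This family vanishes for $t\ge1/2$ and on all faces except the zeroth. It is tame, because for $t\ge1/2$ we may replace the radial projection $y$ by any Lipschitz extension. It has the required mass and carrier.

We claim that
$$\operatorname{sw}\Theta(\mathbf 1)=[M].\tag{5.2}$$
Put $U=0$ on $E_0$, and choose inductively chains $U(\sigma)$ with
$$\partial U(\sigma)=\operatorname{sw}\Theta(\sigma)+M_\sigma+U(\partial^*\sigma).$$
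For $\dim\sigma=m-i$, the right side is a $(j+i)$-cycle in the balls $B(x_\alpha,a_i\eta s_\alpha)$, $\alpha\in\sigma$. Proposition 3.2 provides a filling in the balls $B(x_\alpha,a_{i+1}\eta s_\alpha)$. For vertices, $U(\sigma)$ has dimension $n+1$ and is zero. Summing over the vertices and using $\partial^*\mathbf 1=0$ gives (5.2).

From now on $\eta$ and $R$ are constants depending only on $n$.

**Step 3: moving the fibers into a bounded vector space.** Put $K_i=C^{m-i}(Y)$. Triangulate $Y$ finely and approximate $u$ by a simplicial map on a subdivision of $N$. Pullback, followed by the dual of subdivision, gives a chain map $\kappa\colon K\to E$ with $\kappa(\mathbf 1)=\mathbf 1$. If the triangulation is fine enough, then:

(L) *For any simplex $\tau_0$ of $Y$, the supports of the $\kappa(\tau)$ with $\tau\cap\tau_0\ne\emptyset$ lie in a common subset of $N$ of diameter at most $3R+2$.*

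Such a subset contains at most $C$ simplices.

For a vertex $\alpha$ of $N$, let $E_0(\alpha)$ be the space of cocycles in $E_0$ supported within distance $3R+2$ of $\alpha$. Its dimension is at most $C$. Its elements satisfy $|M_e|\le\mu$, where $\mu=CQ^*$ does not depend on $\alpha$.

Take $\Pi$ from Corollary 4.2 for this $\mu$, and apply the corollary to a basis of each $E_0(\alpha)$. We get linear maps $k_\alpha\colon E_0(\alpha)\to\mathcal G_1$ whose values have mass at most $CQ^*$ and satisfy
$$M_e+\partial k_\alpha(e)\in\Pi .$$

For each $m$-simplex $\tau$ of $Y$ with $\kappa\tau\ne0$, choose a vertex $\alpha(\tau)$ in the support of $\kappa\tau$ and put $k(\tau)=k_{\alpha(\tau)}(\kappa\tau)$. Put $k(\tau)=0$ otherwise. Extend $k$ linearly to $K_0$, and by zero to the other degrees. Then
$$\Psi=\Theta\kappa+\partial k+k\partial^*\colon K\to\mathcal G$$
is a chain map with $\Psi(\mathbf 1)=\Theta(\mathbf 1)$. The mass of $\Psi(e)$ is at most $CQ^*$ in each of the following cases:

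(a) $e\in K_0$ is arbitrary;

(b) $e\in K_i$, $i\ge1$, is supported on simplices meeting a fixed simplex $\tau_0$.

In case (a), this holds because $\Psi(e)\in\Pi$. In case (b), (L) shows that $\kappa e$ involves at most $C$ simplices, and that $k\partial^*e$ involves at most $C$ of the maps $k_\alpha$.

**Step 4: projection to $\mathbb R^m$.** Let $\psi\colon Y\to\mathbb R^m\subset S^m$ be linear on simplices, with generic images of the vertices. No point lies in the images of $m+1$ pairwise disjoint simplices of dimension less than $m$. Choose a triangulation $X$ of $S^m$ that is linear near $\psi(Y)$ and in general position with respect to $\psi$. Take it so fine that no simplex of $X$ meets $m+1$ such images.

Counting intersections defines a chain map
$$\iota\colon C_i(X)\to K_i,\qquad \iota(\sigma)=\sum_{\dim\tau=m-i}\#\big(\tau\cap\psi^{-1}\sigma\big)\,\tau,$$
with $\iota[X]=\mathbf 1$.

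Let $\dim\sigma\ge1$. A maximal disjoint collection of simplices occurring in $\iota(\sigma)$ has at most $m$ members. So $\iota(\sigma)$ is a sum of at most $m$ cochains of type (b). Together with (a), this shows that $\Psi\iota(\sigma)$ has mass at most $CQ^*$ for every simplex $\sigma$ of $X$.

Order the vertices of $X$. By the Dold–Kan correspondence [GJ99, III.2], the chain map $\Psi\iota$ comes from a simplicial map $X\to G$. This is a continuous family $F$ of $j$-cycles over $S^m$, tame on each simplex.

The restriction $F|_\sigma$ equals $\Psi\iota(\sigma)$ plus a sum of degeneracies of the families $\Psi\iota(\sigma')$, where $\sigma'$ runs over the proper faces of $\sigma$. By naturality, this formula depends only on $\dim\sigma$. Hence $F$ has mass at most $CQ^*$.

Degenerate families sweep zero chains. By (5.2),
$$\sum_{\dim\sigma=m}\operatorname{sw}(F|_\sigma)=\operatorname{sw}\Psi\iota[X]=[M].$$
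So $F$ is a sweepout. □

## 6 The lower bound

We need the Heintze–Karcher estimate [HK78] in a local form for singular chains.

**Lemma 6.1.** *Let $1\le i\le n-1$ and $\rho>0$. Suppose that an $i$-chain $T$ satisfies*
$$|T|\le|T+\partial S|+|S|/\rho$$
*for all $(i+1)$-chains $S$. If $x\in\operatorname{spt}T$ and $\operatorname{spt}\partial T$ misses $B(x,4\rho)$, then $\operatorname{vol}B(x,\rho)\le C\rho^{n-i}|T|$.*

*Proof.* Take for $S$ the track of $T$ under a smooth flow. This shows that $T$ defines an integral varifold with mean curvature at most $1/\rho$ in $B(x,4\rho)$. We use two consequences.

- If a smooth function $v$ has a local maximum on $\operatorname{spt}T$ at a point of $B(x,4\rho)$, then the sum of the $i$ smallest eigenvalues of $\operatorname{Hess}v$ there is at most $|\nabla v|/\rho$ [Whi16].
- By the monotonicity formula [Sim83], $|T\llcorner B(y,\tau)|\ge c\tau^i$ for all $y\in\operatorname{spt}T\cap\bar B(x,3\rho)$, once $\tau$ is small enough in terms of $M$ and $\rho$.

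Put $d=\operatorname{dist}(\cdot,\operatorname{spt}T)$. We claim that, on $\{d>0,\ d+d_x<3\rho\}$,
$$\Delta d\le\frac{n-i-1}{d}+\frac1\rho\tag{6.1}$$
in the sense of distributions. Since $d$ is semiconcave, it suffices to check this at a point $z$ where $d$ is twice differentiable.

Let $\gamma\colon[0,t]\to M$ be a shortest path from $\operatorname{spt}T$ to $z$, starting at $y$. Let $P_s$ be parallel transport along it. Let $\psi\le d$ be smooth near $z$, with $\psi(z)=t$.

For $\xi=\xi^\perp+a\gamma'(0)\in T_yM$, let $L(\xi)$ be the length of the curve
$$s\mapsto\exp_{\gamma(s)}P_s\big(\xi^\perp+(1-s/t)a\gamma'(0)\big).$$
The variation formulas and $\sec\ge0$ give $dL_0(\xi)=-a$ and $\operatorname{Hess}_0L\le0$. The function
$$\varphi(\exp_y\xi)=\psi(\exp_zP_t\xi^\perp)-L(\xi)$$
has a local maximum on $\operatorname{spt}T$ at $y$, and its gradient there is $\gamma'(0)$. For $b>0$, the function $v=e^{b\varphi}/b$ satisfies, at $y$,
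$$|\nabla v|=1,\qquad \operatorname{Hess}v(\xi,\xi)\ge\operatorname{Hess}\psi(P_t\xi^\perp,P_t\xi^\perp)+ba^2 .$$

Take $b$ large. Then the $i$ smallest eigenvalues of $\operatorname{Hess}\psi$ on $\gamma'(t)^\perp$ have sum at most $1/\rho$. Since $\psi\le d_y$, the remaining $n-i-1$ eigenvalues are at most $1/t$, and the radial second derivative is nonpositive. Letting $\operatorname{Hess}\psi$ approach $\operatorname{Hess}d$ proves (6.1).

Let $\chi$ be a nonincreasing Lipschitz function of $d+d_x$, equal to 1 up to $2\rho$ and to 0 from $5\rho/2$ on. Then $\chi=1$ on $B(x,\rho)$ and $\langle\nabla\chi,\nabla d\rangle\le0$. Put $I(t)=\int_{\{d=t\}}\chi$. By (6.1) and the coarea formula, the function
$$e^{-t/\rho}\,t^{1+i-n}I(t)$$
is essentially nonincreasing.

The density bound and a covering argument give $\int_0^\tau I\le C\tau^{n-i}|T|$ for small $\tau$. Therefore $I(t)\le Ct^{n-i-1}|T|$ for almost all $t\le\rho$. Integration over $[0,\rho]$ proves the lemma. □

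**Proposition 6.2.** $W_j(M)\ge cQ_m(M)$.

*Proof.* Fix a ball $B(x,r)$ of volume $V$. Suppose that a sweepout has mass at most $L=\epsilon V/r^m$. We derive a contradiction when $\epsilon=\epsilon(n)$ is small.

Choose $\Gamma$ as in Section 2, with $|\Gamma(\sigma)|\le Lr^{\dim\sigma}$. Choose an $m$-cycle $\zeta$ with $\Gamma(\zeta)=[M]$. Put $\rho=r/(10m)$ and $B_i=B(x,r-4i\rho)$ for $0\le i\le m$.

We construct chains $S(\sigma)$ by induction on $i=\dim\sigma<m$, such that $|S(\sigma)|\le CLr^{i+1}$ and the chain
$$R(\sigma)=\Gamma(\sigma)+S(\partial\sigma)+\partial S(\sigma)$$
misses $B_{i+1}$.

At step $i$, the chain $T(\sigma)=\Gamma(\sigma)+S(\partial\sigma)$ has mass at most $CLr^i$. Its boundary is $R(\partial\sigma)$, which misses $B_i$. By compactness, choose $S(\sigma)$ to minimize
$$|T(\sigma)+\partial S|+|S|/\rho .$$
Then $|S(\sigma)|\le\rho|T(\sigma)|$ and $|R(\sigma)|\le|T(\sigma)|$.

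If $R(\sigma)$ met $B_{i+1}$, then Lemma 6.1 and Bishop–Gromov would give $|R(\sigma)|\ge cVr^{i-m}$. This is impossible for small $\epsilon$, so the induction goes through.

For $\dim\sigma=m$, the $n$-chain $T(\sigma)$ has no boundary in $B_m$. Its mass is at most $C\epsilon V<\operatorname{vol}B_m$. By the constancy theorem, it vanishes in $B_m$. But $T(\zeta)=\Gamma(\zeta)=[M]$, a contradiction. □

## 7 Comparison with Urysohn widths

**Lemma 7.1.** *With $\delta$ as in Proposition 5.2, every $\delta$-thick ball has radius at most $Cw_m(M)$.*

*Proof.* Otherwise, after rescaling, there are manifolds $M_l$ with $w_m(M_l)\to0$ that contain $\delta$-thick unit balls. Pass to a pointed limit at their centers. It is a nonnegatively curved Alexandrov space, of some dimension $k$.

By Bishop–Gromov, its closed unit ball contains at most $(5/\delta)^k$ points with pairwise distances at least $\delta$. Since $A\ge5^n$, we must have $k>m$.

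Near a regular point of the limit, $k$ distance functions form a chart [BGP92]. By Perelman's fibration theorem [Per93] (see also [Fuj20, Section 2.5]), their lifts define, for large $l$, a bundle projection $f_l$ from a subset of $M_l$ onto a fixed $k$-cube. This bundle has a continuous section, and $f_l$ is $\sqrt k$-Lipschitz.

Compose the section with a map almost realizing $w_m(M_l)$. We obtain maps from the cube to $m$-dimensional polyhedra with arbitrarily small fibers. This contradicts Lebesgue's covering theorem. □

*Proof of Theorem 1.3.* Propositions 5.2 and 6.2 give
$$cQ_m\le W_j\le CQ^*\le CQ_m .$$
This proves the first comparison and the assertions about parameter spaces.

Lemma 7.1 gives $Q^*\le Cw_mQ_{m+1}$. Consequently
$$Q_m/Q_{m+1}\le Cw_m\tag{7.1}$$
for all $1\le m\le n-1$. It also holds for $m=0$, because $Q_0=\operatorname{vol}M$, $w_0=\operatorname{diam}M$ and $Q_1\ge\operatorname{vol}M/\operatorname{diam}M$.

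By Bishop's inequality, $Q_n$ is the volume of the Euclidean unit ball. Theorem 1.1 now gives
$$\prod_{m=0}^{n-1}\frac{Q_m}{Q_{m+1}}\asymp\operatorname{vol}M\asymp\prod_{m=0}^{n-1}w_m .$$
So each inequality (7.1) also holds in the opposite direction, with a different constant. Multiplying those with $m\ge n-j$ yields $Q_{n-j}\asymp w_{n-j}\cdots w_{n-1}$. □

## 8 Concluding remarks

Our sweepouts are families of cycles. We have not shown that they can be taken to be the fibers of a map $M\to\mathbb R^{n-j}$.

The use of finite coefficients is essential to the argument. It is the reason why a space $\Pi$ of bounded dimension consists of cycles of bounded mass. We do not know whether Theorem 1.3 holds for integral cycles.

The widths $W_j$ are the first terms of the volume spectra defined by cup powers [Gut09]. It is natural to ask whether the remaining terms also agree, uniformly, with those of the box.
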